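\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}
\title{Entropy and Critical Exponents of Smooth Actions up to Orbit Equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

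\begin{abstract}
We define a numerical invariant of stable orbit equivalence, the critical exponent of a probability measure-preserving equivalence relation. It vanishes for free ergodic actions of positive entropy, and it is positive for nonamenable ergodic relations generated by smooth maps. Thus a free ergodic action of a nonamenable group with positive Rokhlin or sofic entropy has no smooth model, even up to orbit equivalence. The same holds for every nontrivial Bernoulli shift of a nonamenable group. We compute the exponent for actions of Fuchsian groups on tori and other homogeneous spaces. We deduce that the $\mathrm{II}_1$ factors associated to the irreducible polynomial representations of $\SL_2(\ZZ)$ are pairwise nonisomorphic, and that $L(\ZZ^2\rtimes\Gamma)$ determines the Hausdorff dimension of the limit set of a finitely generated nonamenable subgroup $\Gamma$ of $\SL_2(\ZZ)$. The proofs compare the spectral radius of a random walk with the number of itineraries along its paths, and make no use of relative property (T).
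\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with how much of the entropy of a smooth action can be seen in its orbit equivalence relation. For a single transformation, entropy is the basic obstruction to having a smooth model: Kushnirenko showed in \cite{Ku} that a diffeomorphism of a compact manifold has finite entropy. The obstruction disappears if we ask for a smooth model only up to orbit equivalence. Indeed, by the theorems of Dye and Ornstein--Weiss \cite{OW}, every free ergodic probability measure-preserving (p.m.p.) action of an infinite amenable group is orbit equivalent to an irrational rotation.

For nonamenable groups we have the sofic entropy of Bowen \cite{BowSofic} and the Rokhlin entropy of Seward \cite{SewKrieger}. The Rokhlin entropy of an ergodic action is the infimum of the Shannon entropies of its countable generating partitions, and it is an upper bound for sofic entropy. Smooth actions of nonamenable sofic groups on compact manifolds have nonpositive sofic entropy (see \cite{Bur}). By itself this says little about their orbit equivalence classes, since entropy is not an orbit equivalence invariant. For instance, all nontrivial Bernoulli shifts of a free group are orbit equivalent \cite{BowOE}. So one is led to ask whether a Bernoulli shift of a free group, or any positive entropy action of a nonamenable group, is orbit equivalent to a smooth action.

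Several obstructions of this kind are known. Hjorth \cite{Hj} separated Bernoulli shifts of free groups from profinite actions, and Epstein--Tsankov \cite{ET} gave a general criterion in terms of the Koopman representation. Hayes \cite{Hay} showed that completely positive entropy forces strong ergodicity for nonamenable sofic groups. Bowen showed that weakly compact actions of nonamenable groups have zero entropy (see \cite{BowSurvey}). All of these detect some form of compactness or almost invariance. They do not apply to an action such as $\SL_2(\ZZ)\actson\TT^2$, whose Koopman representation on the functions of mean zero is tempered.

A related problem is to tell smooth actions of the same group apart. The best studied examples come from Popa's factor $L(\ZZ^2\rtimes\SL_2(\ZZ))$ \cite{Popa}. One may replace $\SL_2(\ZZ)$ by a subgroup, or $\ZZ^2$ by another integral representation as in \cite{Val}, or the torus by a homogeneous space as in \cite{IS}. Cost and $\ell^2$-Betti numbers \cite{Gab} take the same values on all free actions of a given free group. Relative property (T) produces uncountably many orbit inequivalent actions \cite{GP,IoSL2}, and so does spectral gap for profinite actions \cite{IoProf}. As far as we know, however, these methods do not decide whether the factor of a fixed free subgroup of $\SL_2(\ZZ)$ acting irreducibly on $\ZZ^n$ determines $n$.

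We solve both problems with one invariant $\delta(\cR)\in[0,\infty]$, defined for every countable p.m.p.\ equivalence relation $\cR$. Given finitely many partial isomorphisms in $\cR$, regard two points as far apart if every word in these maps which takes one to the other has a domain of small measure. Roughly, $\delta(\cR)$ is the exponent of convergence of the resulting Poincar\'e series. The precise definition is Definition \ref{D:exponent}.

To state the main theorem we need some terminology. We say that $\cR$ is \emph{Lipschitz} if it is isomorphic to a relation on a Borel subset of some $\RR^d$ which is contained in the union of the graphs of countably many Lipschitz maps $\RR^d\to\RR^d$. No assumption is made on the invariant probability measure. By cutting a manifold into pieces which lie in charts, we see that the orbit relation of any countable group of $C^1$ diffeomorphisms is Lipschitz, whether or not the manifold is compact. So is the holonomy relation of a $C^1$ foliation with a finite invariant transverse measure. Two ergodic relations are \emph{stably isomorphic} if they have isomorphic restrictions to sets of positive measure.

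Let $H$ be a connected Lie group and $\Lambda$ a cocompact lattice in $H$. An \emph{affine transformation} of $H/\Lambda$ is a map $\gamma(y\Lambda)=h\,a(y)\Lambda$, where $h\in H$ and $a$ is an automorphism of $H$ with $a(\Lambda)=\Lambda$. It preserves the Haar probability measure, and its derivative is the linear map $D\gamma=\Ad(h)\circ da$ of the Lie algebra. Fix an inner product on the Lie algebra, let $\sigma_1,\dots,\sigma_n$ be the singular values of $D\gamma$, and put
\[J(\gamma)=\prod_{i=1}^n\max(1,\sigma_i).\]
For a countable group $\Gamma$ of affine transformations, set
\[\delta_J(\Gamma)=\inf\Big\{s>0:\sum_{\gamma\in\Gamma}J(\gamma)^{-s}<\infty\Big\}.\]
For a discrete subgroup $\Gamma$ of $\SL_2(\RR)$ or $\PSL_2(\RR)$, we write $\delta_\Gamma$ for its Poincar\'e exponent, the exponent of convergence of $\sum_\gamma\|\gamma\|^{-2s}$. If $\Gamma$ is finitely generated and nonamenable, this is the Hausdorff dimension of its limit set \cite{Pat,Sul}. Lastly, if $\pi$ is a finite-dimensional continuous representation of $\SL_2(\RR)$, then $\pi(\mathrm{diag}(t,t^{-1}))$ has eigenvalues $t^{m_1},\dots,t^{m_n}$ for some integers $m_i$. We let $w(\pi)$ be the sum of the positive $m_i$.

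\begin{theorem}\label{T:main}
Let $\cR$ be a countable p.m.p.\ equivalence relation.

(i) Stably isomorphic ergodic relations have the same exponent, and $\delta(\cS)\le\delta(\cR)$ for every subrelation $\cS$ of $\cR$.

(ii) If $\cR$ is hyperfinite, or is the orbit relation of an action which factors onto a nontrivial Bernoulli shift, then $\delta(\cR)=0$.

(iii) If $\cR$ is ergodic, nonamenable and Lipschitz, then $\delta(\cR)>0$.

(iv) Suppose that $\cR$ is the orbit relation of a countable group $\Gamma$ of affine transformations acting essentially freely on $H/\Lambda$. Then $\delta(\cR)\le\delta_J(\Gamma)$. Equality holds in each of the following cases:
\begin{itemize}
\item[(a)] $\Gamma$ is infinite and word hyperbolic, and its word length satisfies $|\gamma|\le C(1+\log\|D\gamma\|)$ for some constant $C$;
\item[(b)] $\Gamma$ is the image of a nonamenable discrete subgroup $\Gamma_0$ of $\SL_2(\RR)$ under a homomorphism whose composition with $D$ extends to a nontrivial continuous representation $\pi$ of $\SL_2(\RR)$.
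\end{itemize}
In case (b) we have
\[\delta(\cR)=\frac{2\delta_{\Gamma_0}}{w(\pi)}.\]
\end{theorem}

Together with Seward's extension of Sinai's factor theorem \cite{SewSinai}, the first three parts answer the question on smooth models.

\begin{cor}\label{C:entropy}
Let $G\actson(Y,\eta)$ be a free ergodic p.m.p.\ action of a countable group. Suppose that its orbit relation, or some ergodic subrelation of it, is stably isomorphic to a nonamenable ergodic Lipschitz relation. Then the action has no nontrivial Bernoulli factor, and its Rokhlin entropy is zero. In particular, if $G$ is sofic, its sofic entropy is nonpositive for every sofic approximation.
\end{cor}

For example, every free action stably orbit equivalent to $\SL_2(\ZZ)\actson\TT^2$ has zero Rokhlin entropy.

The last part of the theorem distinguishes von Neumann algebras. For $n\ge2$, let $\pi_n$ be the representation of $\SL_2(\RR)$ on binary forms of degree $n-1$, and identify the forms with integer coefficients with $\ZZ^n$. For a nonamenable subgroup $\Gamma$ of $\SL_2(\ZZ)$ we obtain a $\mathrm{II}_1$ factor
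\[M_n(\Gamma)=L(\ZZ^n\rtimes\pi_n(\Gamma)).\]

\begin{cor}\label{C:tori}
Let $\Gamma,\Gamma'$ be nonamenable subgroups of $\SL_2(\ZZ)$, and let $n,n'\ge2$. If $M_n(\Gamma)$ and $M_{n'}(\Gamma')$ are stably isomorphic, then
\[\frac{\delta_\Gamma}{\lfloor n^2/4\rfloor}=\frac{\delta_{\Gamma'}}{\lfloor n'^2/4\rfloor}.\]
In particular, the factors $M_n(\Gamma)$, $n\ge2$, are pairwise not stably isomorphic, and $L(\ZZ^2\rtimes\Gamma)$ determines $\delta_\Gamma$. The factors $L((\ZZ^2)^k\rtimes\Gamma)$, $k\ge1$, are also pairwise not stably isomorphic.
\end{cor}

\begin{cor}\label{C:homogeneous}
Let $\Lambda$ be a cocompact lattice and $\Gamma$ a nonamenable discrete subgroup of $\PSL_2(\RR)$. Then the orbit relation of $\Gamma\actson\PSL_2(\RR)/\Lambda$ has exponent $\delta_\Gamma$, and the stable isomorphism class of the crossed product determines $\delta_\Gamma$. In particular, every number in $(0,1)$ is the exponent of a free, mixing, real-analytic action of the free group $\mathbb F_2$ on the closed three-manifold $\PSL_2(\RR)/\Lambda$.
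\end{cor}

We remark that the counting of itineraries in our proofs is that of Kushnirenko \cite{Ku} and Ruelle \cite{Ru}. The difficulty is that an orbit equivalence is controlled only off a set of small measure, and almost every long path enters that set. We therefore count only the paths which avoid it. These are exponentially rare, but the rate is small, and nonamenability supplies a fixed exponential gain through the spectral radius. The exact values come from Haagerup's inequality \cite{Haa} and from a construction of free semigroups in the manner of Bishop--Jones \cite{BJ}, which we give in the appendix.

\section{Proof of the Main Theorem}

Throughout, $(X,\mu)$ is a standard probability space and $\cR$ is a measure-preserving Borel equivalence relation on $X$ with countable classes. We give $\cR$ the measure
\[\nu(E)=\int_X|\{y:(x,y)\in E\}|\,d\mu(x).\]
Let $[[\cR]]$ be the set of Borel bijections $\psi$ between Borel subsets of $X$ whose graph $\gr(\psi)=\{(x,\psi x):x\in\dom\psi\}$ lies in $\cR$. Let $[\cR]$ be the group of those which are bijections of $X$. For $\Psi\subseteq[[\cR]]$ we write $\gr(\Psi)$ for the union of the graphs of its members. Recall that $\cR$ is amenable if and only if it is hyperfinite off a null set \cite{CFW}.

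\begin{definition}\label{D:exponent}
Let $\Psi\subseteq[[\cR]]$ be finite. A \emph{$\Psi$-word} is a composition $\omega=\psi_\ell\cdots\psi_1$ with $\ell\ge1$ and $\psi_j\in\Psi$, defined on the set of all points where the composition makes sense. For $(x,y)\in\cR$ and $s>0$ put
\[m_\Psi(x,y)=\sup\{\mu(\dom\omega):\omega\text{ is a $\Psi$-word and }\omega(x)=y\},\qquad Z_s(\Psi)=\int_{\cR}m_\Psi^s\,d\nu,\]
where $\sup\varnothing=0$. We call $s$ \emph{admissible} if for every Borel $E\subseteq\cR$ with $\nu(E)<\infty$ and every $\varepsilon>0$, there is a finite $\Psi\subseteq[[\cR]]$ with
\[\nu(E\setminus\gr(\Psi))<\varepsilon\quad\text{and}\quad Z_s(\Psi)<\infty.\]
The \emph{critical exponent} $\delta(\cR)$ is the infimum of the admissible $s$, with $\inf\varnothing=\infty$.
\end{definition}

The definition refers only to $\cR$ and $\mu$ and is insensitive to null sets, so $\delta(\cR)$ is an isomorphism invariant. Cutting the members of $\Psi$ into smaller pieces does not change $\gr(\Psi)$ and can only decrease $Z_s(\Psi)$. This plays the role of passing to finer partitions in the definition of entropy.

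\begin{proposition}\label{P:invariance}
If $\cS\subseteq\cR$ is a subrelation, then $\delta(\cS)\le\delta(\cR)$. If $\cR$ is ergodic and $\mu(Y)>0$, then $\delta(\cR|_Y)=\delta(\cR)$.
\end{proposition}

\begin{proof}
Multiplying $\mu$ by a constant $c$ multiplies $Z_s$ by $c^{1+s}$, so we need not normalize the measure on $Y$. Given a finite $\Psi\subseteq[[\cR]]$, restrict each $\psi\in\Psi$ to $\{x:(x,\psi x)\in\cS\}$. We obtain $\Psi'\subseteq[[\cS]]$ with $\gr(\Psi')=\gr(\Psi)\cap\cS$ and $m_{\Psi'}\le m_\Psi$. Hence $\delta(\cS)\le\delta(\cR)$. The same argument gives $\delta(\cR|_Y)\le\delta(\cR)$.

For the reverse inequality, use ergodicity to find a partition $X=X_1\sqcup\dots\sqcup X_n$ modulo null sets and maps $\theta_i\in[[\cR]]$ with domain $X_i$ and range in $Y$. Define $q\colon\cR\to\cR|_Y$ by $q(x,y)=(\theta_ix,\theta_jy)$ for $x\in X_i$, $y\in X_j$. It is injective and preserves $\nu$ on each of the $n^2$ sets $\cR\cap(X_i\times X_j)$.

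Let $s$ be admissible for $\cR|_Y$, let $E\subseteq\cR$ have finite measure, and let $\varepsilon>0$. Choose a finite $\Psi'\subseteq[[\cR|_Y]]$ with $\nu(q(E)\setminus\gr(\Psi'))<\varepsilon/n^2$ and $Z_s(\Psi')<\infty$. Set
\[\Psi=\{\theta_j^{-1}\psi\theta_i:\psi\in\Psi',\ 1\le i,j\le n\}.\]
Then $\nu(E\setminus\gr(\Psi))<\varepsilon$. The map $\theta_i\theta_j^{-1}$ is empty if $i\ne j$, and is a restriction of the identity if $i=j$. So every $\Psi$-word is a restriction of $\theta_j^{-1}\omega\theta_i$ for some $i,j$ and some $\Psi'$-word $\omega$. Thus $m_\Psi\le m_{\Psi'}\circ q$, and $Z_s(\Psi)\le n^2Z_s(\Psi')<\infty$.
\end{proof}

\begin{proposition}\label{P:zero}
If $\cR$ is hyperfinite, or is the orbit relation of an action $G\actson(X,\mu)$ which factors onto a nontrivial Bernoulli shift, then $\delta(\cR)=0$.
\end{proposition}

\begin{proof}
Fix $s,\varepsilon>0$ and a set $E\subseteq\cR$ of finite measure. If $\cR$ is hyperfinite, there is a subrelation $\cS$, with classes of size at most some $n$, such that $\nu(E\setminus\cS)<\varepsilon$. Write $\cS=\gr(\Psi)$ with $\Psi$ finite. Then $m_\Psi$ vanishes off $\cS$, so $Z_s(\Psi)\le n$.

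In the second case we may therefore assume, by \cite{OW}, that $G$ is nonamenable. Choose a finite symmetric $S\subseteq G$ whose graphs cover $E$ up to measure less than $\varepsilon$. There is a Borel map $\alpha\colon X\to\{0,1\}$ such that the variables $\alpha(gx)$, $g\in G$, are independent and take each value with probability at most some $p<1$. Choose $M$ with $|S|p^{sM}<1$. By F\o lner's criterion there are $c>0$ and a finite $F_0\subseteq G$ with $|F_0P|\ge(1+c)|P|$ for all finite $P\subseteq G$. So a suitable power $F$ of $F_0$ satisfies
\[|FP|\ge M|P|\quad\text{for all finite }P\subseteq G.\]
Let $\cQ$ be the partition of $X$ according to the values $(\alpha(fx))_{f\in F}$, and let $\Psi=\{g|_Q:g\in S,\ Q\in\cQ\}$.

Consider a $\Psi$-word $\omega$ whose letters are restrictions of $g_1,\dots,g_\ell\in S$. Put $h_0=e$, $h_j=g_j\cdots g_1$ and $P=\{h_0,\dots,h_{\ell-1}\}$. The word lengths of the elements of $P$ include every nonnegative integer less than $|h_\ell|_S$, so $|P|\ge|h_\ell|_S$. For each $g\in FP$ the function $\alpha(gx)$ is constant on $\dom\omega$. Hence $\mu(\dom\omega)\le p^{M|h_\ell|_S}$. As $\omega$ is a restriction of $h_\ell$, we conclude that
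\[Z_s(\Psi)\le\sum_{h\in\langle S\rangle}p^{sM|h|_S}\le\sum_{n\ge0}\big(|S|p^{sM}\big)^n<\infty.\qedhere\]
\end{proof}

We turn to lower bounds. For $\theta\in[\cR]$ define a unitary on $L^2(\cR,\nu)$ by $(u_\theta\xi)(x,y)=\xi(x,\theta^{-1}y)$. A list $\Theta=(\theta_1,\dots,\theta_k)$ in $[\cR]$ is \emph{symmetric} if taking inverses permutes it. In this case we put
\[T_\Theta=\frac1k\sum_{i=1}^ku_{\theta_i},\qquad\rho(\Theta)=\|T_\Theta\|.\]
The following form of Kesten's criterion is known (see \cite{BHI}). We include the short proof.

\begin{lemma}\label{L:kesten}
If $\cR$ is ergodic and nonamenable, there is a symmetric list $\Theta$ with $\rho(\Theta)<1$.
\end{lemma}

\begin{proof}
Suppose not. Each $T_\Theta$ is self-adjoint and satisfies $|\ip{T_\Theta\xi,\xi}|\le\ip{T_\Theta|\xi|,|\xi|}$. So there are unit vectors $\xi$ with $\ip{T_\Theta\xi,\xi}$ arbitrarily close to $1$, and these are almost fixed by every $u_{\theta_i}$. Taking a weak$^*$ limit of the states $f\mapsto\int f|\xi|^2\,d\nu$, we get a state $\Phi$ on $L^\infty(\cR)$ which is invariant under the action of $[\cR]$ on the second coordinate.

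View $L^\infty(X)$ inside $L^\infty(\cR)$ as the functions of the second coordinate. The hypotheses imply that $\mu$ has no atoms and that any two sets of the same measure are carried to each other by $[\cR]$. Thus $\Phi$ agrees with $\mu$ on sets of rational measure, and so on $L^\infty(X)$. The formula $\int P(f)a\,d\mu=\Phi(fa)$, for $a\in L^\infty(X)$, now defines an $[\cR]$-equivariant conditional expectation $P\colon L^\infty(\cR)\to L^\infty(X)$. This is an invariant mean in the sense of \cite{CFW}, a contradiction.
\end{proof}

The next proposition is the main estimate of the paper.

\begin{proposition}\label{P:lower}
Suppose that $X$ is a Borel subset of a complete separable metric space. Let $\Theta=(\theta_1,\dots,\theta_k)$ be a symmetric list in $[\cR]$, let $0<\varepsilon<1/2$ and $N\ge1$, and let $W_0\subseteq X$ be Borel with $\mu(W_0)>1-\varepsilon$. Assume that there are finite Borel partitions $\cQ$ of $W_0$, of arbitrarily small mesh, such that $\theta_i(Q)$ meets at most $N$ atoms of $\cQ$ for every $i$ and every $Q\in\cQ$. Then
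\[\delta(\cR)\ge\frac{2\log\big((1-2\varepsilon)/\rho(\Theta)\big)}{\log\big(N/(1-2\varepsilon)\big)}.\]
\end{proposition}

\begin{proof}
Let $s$ be admissible. Choose a finite $\Psi\subseteq[[\cR]]$ with $Z_s(\Psi)<\infty$ and
\[\nu\Big(\bigcup_i\gr(\theta_i)\setminus\gr(\Psi)\Big)<\mu(W_0)-(1-\varepsilon).\]
The set of $x\in W_0$ such that $(x,\theta_ix)\in\gr(\Psi)$ for all $i$ has measure greater than $1-\varepsilon$. It splits into finitely many Borel sets, on each of which every $\theta_i$ agrees with a single member of $\Psi$. By inner regularity we may shrink these to compact sets whose union $W$ still has measure greater than $1-\varepsilon$. Fix a partition $\cQ$ as in the hypothesis, with mesh less than the distance between any two of these compact sets. Then
\begin{equation}\label{E:agree}
\text{for all $i$ and $Q\in\cQ$, there is $\psi\in\Psi$ which is defined and equal to $\theta_i$ on $Q\cap W$.}
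\end{equation}

Let $\ell$ be a positive even integer. For $\mathbf i\in\{1,\dots,k\}^\ell$ and $x\in X$, put $x_0=x$ and $x_j=\theta_{i_j}x_{j-1}$. Let
\[A_{\mathbf i}=\{x:x_0,\dots,x_\ell\in W\}.\]
We first bound the average measure of these sets from below. The operator
\[Kf=1_W\cdot\frac1k\sum_{i=1}^k(1_Wf)\circ\theta_i\]
on $L^2(X,\mu)$ is self-adjoint, and $\ip{K1,1}\ge1-2\varepsilon$. Since $\ell$ is even, Jensen's inequality for the spectral measure of the vector $1$ gives
\begin{equation}\label{E:survive}
\frac1{k^\ell}\sum_{\mathbf i}\mu(A_{\mathbf i})=\ip{K^\ell1,1}\ge b_\ell,\qquad\text{where }b_\ell=(1-2\varepsilon)^\ell.
\end{equation}

Partition $A_{\mathbf i}$ according to the atoms of $\cQ$ which contain $x_0,\dots,x_\ell$. There are at most $n_\ell=|\cQ|N^\ell$ classes. By (\ref{E:agree}), on each class $C$ the map $x\mapsto x_\ell$ is the restriction of a single $\Psi$-word. So $m_\Psi(x,x_\ell)\ge\mu(C)$ for $x\in C$. The classes of measure less than $b_\ell/(2n_\ell)$ have total measure at most $b_\ell/2$. Put
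\[E_\ell=\{(x,y)\in\cR:m_\Psi(x,y)\ge b_\ell/(2n_\ell)\}.\]
It follows from (\ref{E:survive}) that
\begin{equation}\label{E:hit}
\frac1{k^\ell}\sum_{\mathbf i}\mu(\{x:(x,x_\ell)\in E_\ell\})\ge\frac{b_\ell}2.
\end{equation}

By Markov's inequality, $\nu(E_\ell)\le Z_s(\Psi)(2n_\ell/b_\ell)^s$. Let $\Delta\subseteq\cR$ be the diagonal. Then $\|1_\Delta\|_2=1$ and $u_\theta1_\Delta=1_{\gr(\theta)}$. Hence the left side of (\ref{E:hit}) equals $\ip{T_\Theta^\ell1_\Delta,1_{E_\ell}}$, which is at most $\rho(\Theta)^\ell\nu(E_\ell)^{1/2}$. Therefore
\[\Big(\frac{b_\ell}2\Big)^2\le\rho(\Theta)^{2\ell}\,Z_s(\Psi)\Big(\frac{2|\cQ|N^\ell}{b_\ell}\Big)^s.\]
Neither $\Psi$ nor $\cQ$ depends on $\ell$. Taking logarithms, dividing by $\ell$ and letting $\ell\to\infty$, we find
\[2\log\frac{1-2\varepsilon}{\rho(\Theta)}\le s\log\frac N{1-2\varepsilon}.\]
As this holds for every admissible $s$, the proposition follows.
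\end{proof}

\begin{theorem}\label{T:lipschitz}
If $\cR$ is ergodic, nonamenable and Lipschitz, then $\delta(\cR)>0$.
\end{theorem}

\begin{proof}
We may assume that $X\subseteq\RR^d$ and that $\cR$ is covered by the graphs of Lipschitz maps $f_1,f_2,\dots$ of $\RR^d$. Take $\Theta$ from Lemma \ref{L:kesten}, and $\varepsilon>0$ with $1-2\varepsilon>\rho(\Theta)$. There are an integer $n$ and a bounded Borel set $W_0\subseteq X$, with $\mu(W_0)>1-\varepsilon$, such that
\[\theta_ix\in\{f_1(x),\dots,f_n(x)\}\quad\text{for all $i$ and all }x\in W_0.\]
Let $L$ be a Lipschitz constant for $f_1,\dots,f_n$. Partition $\RR^d$ by a grid of half-open cubes of side $r$. The image of a cube under one of these maps has diameter at most $L\sqrt d\,r$, so it meets at most $(L\sqrt d+2)^d$ cubes. Thus the induced partitions of $W_0$ satisfy the hypothesis of Proposition \ref{P:lower} with $N=n(L\sqrt d+2)^d$, for every $r$. The resulting lower bound is positive.
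\end{proof}

For the rest of the section, $X=H/\Lambda$ is as in the introduction, $n=\dim H$, and $\cR$ is the orbit relation of a countable group $\Gamma$ of affine transformations acting essentially freely. We record some elementary facts.

The inner product on the Lie algebra $\mathfrak h$ defines a right-invariant Riemannian metric on $H$, and so a metric $d$ on $X$ whose volume is a multiple of $\mu$. For $x\in X$ and $v\in\mathfrak h$ put $e_x(v)=\exp(v)x$, and let $B(r)$ be the open ball of radius $r$ about $0$ in $\mathfrak h$. By compactness there is $r_0>0$ such that, for every $x\in X$,
\begin{equation}\label{E:chart}
\tfrac12|v-v'|\le d(e_x(v),e_x(v'))\le2|v-v'|\quad\text{for }v,v'\in B(r_0),
\end{equation}
and $e_x(B(r_0))$ contains the open ball of radius $r_0/2$ about $x$. For every affine transformation $\gamma$ we have
\begin{equation}\label{E:linear}
\gamma(e_x(v))=e_{\gamma x}(D\gamma\,v)\quad\text{for }x\in X,\ v\in\mathfrak h.
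\end{equation}
In particular, $D$ is a homomorphism. Also $|\det D\gamma|=1$, since this is the constant Jacobian of a diffeomorphism of a closed manifold. Hence $J(\gamma^{-1})=J(\gamma)$. Finally, $J(\gamma)=\max_{0\le j\le n}\|\bigwedge^jD\gamma\|$.

\begin{lemma}\label{L:upper}
We have $\delta(\cR)\le\delta_J(\Gamma)$.
\end{lemma}

\begin{proof}
Let $s>\delta_J(\Gamma)$. Any set of finite measure in $\cR$ is covered, up to arbitrarily small measure, by the graphs of a finite set $S\subseteq\Gamma$. Choose $L\ge1$ with $\|D\gamma\|\le L$ for $\gamma\in S$, and a finite Borel partition $\cQ$ of $X$ with mesh less than $r_0/(2L)$. Let $\Psi=\{\gamma|_Q:\gamma\in S,\ Q\in\cQ\}$. It is enough to show that $Z_s(\Psi)<\infty$.

Let $\omega$ be a $\Psi$-word whose letters are restrictions of $\gamma_1,\dots,\gamma_\ell\in S$, and put $\gamma=\gamma_\ell\cdots\gamma_1$. Let $x,x'\in\dom\omega$, and let $x_j,x_j'$ be their images under $\gamma_j\cdots\gamma_1$. For $0\le j<\ell$ these two points lie in the same atom of $\cQ$. In particular, $x'=e_x(v_0)$ with $|v_0|<r_0/L$. Put $v_j=D\gamma_j\,v_{j-1}$, so that $x_j'=e_{x_j}(v_j)$ by (\ref{E:linear}).

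If $|v_{j-1}|<r_0/L$, then $|v_j|<r_0$. If moreover $j<\ell$, then (\ref{E:chart}) improves this to $|v_j|\le2d(x_j,x_j')<r_0/L$. By induction $|D\gamma\,v_0|<r_0$. We have shown that
\[\dom\omega\subseteq e_x\big(B(r_0)\cap(D\gamma)^{-1}B(r_0)\big).\]
The intersection on the right lies in a box with sides $2r_0/\max(1,\sigma_i)$, where the $\sigma_i$ are the singular values of $D\gamma$. So $\mu(\dom\omega)\le C/J(\gamma)$ for a constant $C$ independent of $\omega$. Thus $Z_s(\Psi)\le C^s\sum_{\gamma\in\Gamma}J(\gamma)^{-s}<\infty$.
\end{proof}

For a nonempty finite symmetric $S\subseteq\Gamma$ put $\rho(S)=\|\lambda(1_S)\|/|S|$, where $\lambda$ is the left regular representation. By freeness, the map $(x,\gamma)\mapsto(x,\gamma x)$ identifies $L^2(\cR)$ with $L^2(X)\otimes\ell^2(\Gamma)$, and $u_\gamma$ with $1\otimes\lambda(\gamma)$. So this agrees with our earlier notation.

\begin{lemma}\label{L:affinelower}
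There is a constant $C_n>1$, depending only on $n$, such that for every nonempty finite symmetric $S\subseteq\Gamma$,
\[\delta(\cR)\ge\frac{-2\log\rho(S)}{\log\big(C_n\max_{\gamma\in S}J(\gamma)\big)}.\]
\end{lemma}

\begin{proof}
Let $r>0$ be small, depending on $S$ and $r_0$. Choose a maximal $r$-separated subset of $X$, whose points we call centers. Let $\cQ$ be a Borel partition obtained by assigning each point to a nearest center. Its mesh is at most $2r$.

Let $Q\in\cQ$ have center $x$, and let $\gamma\in S$. By (\ref{E:chart}) and (\ref{E:linear}), $\gamma Q\subseteq e_{\gamma x}(D\gamma\,B(2r))$. For small $r$, the ellipsoid $D\gamma\,B(2r)$ lies in $B(r_0)$. It is covered by at most $\prod_i(4\sigma_i+1)\le5^nJ(\gamma)$ cubes of side $r$. So $\gamma Q$ is covered by at most $5^nJ(\gamma)$ sets of diameter at most $2\sqrt n\,r$.

The centers of the atoms which meet one such set lie within distance $(2\sqrt n+1)r$ of a single point $z$. In the chart $e_z$ they form an $r/2$-separated subset of a ball of radius $2(2\sqrt n+1)r$, so their number is bounded in terms of $n$. Hence $\gamma Q$ meets at most $C_nJ(\gamma)$ atoms. Apply Proposition \ref{P:lower} with $W_0=X$, and let $\varepsilon\to0$.
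\end{proof}

To match the two bounds we use Haagerup's inequality. It was proved for free groups in \cite{Haa} and extended to word hyperbolic groups in \cite{Jol,dlH}. It states that for a word hyperbolic group with a fixed finite generating set, there are $C,\kappa$ such that $\|\lambda(f)\|\le C(1+m)^\kappa\|f\|_2$ whenever $f$ is supported in the ball of radius $m$. In particular,
\begin{equation}\label{E:haagerup}
\rho(S)\le C(1+m)^\kappa|S|^{-1/2}
\end{equation}
for every nonempty symmetric subset $S$ of that ball. Note that $\rho(S)$ may be computed in any subgroup containing $S$.

\begin{theorem}\label{T:affine}
In cases (a) and (b) of Theorem \ref{T:main} we have $\delta(\cR)=\delta_J(\Gamma)$. In case (b) this number is $2\delta_{\Gamma_0}/w(\pi)$.
\end{theorem}

\begin{proof}
(a): Let $S_T=\{\gamma\in\Gamma:J(\gamma)\le T\}$. This set is symmetric. Since $\|D\gamma\|\le J(\gamma)$, it lies in a word ball of radius $O(\log T)$. Lemma \ref{L:affinelower} and (\ref{E:haagerup}) give
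\[\delta(\cR)\ge\limsup_{T\to\infty}\frac{\log|S_T|}{\log T}=\delta_J(\Gamma).\]
The opposite inequality is Lemma \ref{L:upper}.

(b): Write $\bar\gamma\in\Gamma$ for the image of $\gamma\in\Gamma_0$, and put $w=w(\pi)$. Since $\pi$ is nontrivial, $w>0$ and $\ker\pi\subseteq\{\pm1\}$. So the kernel of $\gamma\mapsto\bar\gamma$ lies in $\{\pm1\}$. Write $\gamma=k\,\mathrm{diag}(t,t^{-1})k'$ with $k,k'$ rotations and $t=\|\gamma\|$. The diagonal subgroup is diagonalizable under $\pi$, and the rotations form a compact group. Hence $J(\bar\gamma)=\max_j\|\bigwedge^j\pi(\gamma)\|$ satisfies
\[c^{-1}\|\gamma\|^w\le J(\bar\gamma)\le c\|\gamma\|^w\]
for some constant $c$. Thus $\delta_J(\Gamma)=2\delta_{\Gamma_0}/w$, and by Lemma \ref{L:upper} it remains to prove the lower bound.

Let $0<\beta<2\delta_{\Gamma_0}$. There are arbitrarily large $T$ for which at least $T^\beta$ elements of $\Gamma_0$ satisfy $T/2<\|\gamma\|\le T$; otherwise $\sum_\gamma\|\gamma\|^{-s}$ would converge for all $s>\beta$. Fix such a $T$. Lemma \ref{L:semigroup} provides a finite $A\subseteq\Gamma_0$, and a constant $C$ independent of $T$, such that $|A|\ge T^\beta/C$, every element of $A$ has norm at most $CT$, and the $|A|^m$ products of $m$ elements of $A$ are distinct modulo $\pm1$ for every $m$.

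Let $S_m\subseteq\Gamma$ consist of the images of these products and their inverses. Then $|S_m|\ge|A|^m$, and $J\le c(CT)^{wm}$ on $S_m$. The image of $A$ generates a word hyperbolic group, because up to a finite kernel it is a finitely generated Fuchsian group. The set $S_m$ lies in the ball of radius $m$ of this group. Applying Lemma \ref{L:affinelower} and (\ref{E:haagerup}), and letting $m\to\infty$, we obtain
\[\delta(\cR)\ge\frac{\log|A|}{w\log(CT)}\ge\frac{\beta\log T-\log C}{w\log(CT)}.\]
Now let $T\to\infty$, and then let $\beta\to2\delta_{\Gamma_0}$.
\end{proof}

Theorem \ref{T:main} is the combination of Propositions \ref{P:invariance} and \ref{P:zero}, Theorem \ref{T:lipschitz}, Lemma \ref{L:upper} and Theorem \ref{T:affine}.

\section{Entropy and Crossed Products of Smooth Actions}

We begin with the statement about entropy. We use the following theorem of Seward \cite{SewSinai}: a free ergodic p.m.p.\ action of a countably infinite group which has positive Rokhlin entropy factors onto a nontrivial Bernoulli shift.

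\begin{proof}[Proof of Corollary \ref{C:entropy}]
By parts (i) and (iii) of Theorem \ref{T:main}, the orbit relation of $G\actson(Y,\eta)$ has positive exponent. By part (ii), the action has no nontrivial Bernoulli factor. The group $G$ is infinite, since the orbit relation is nonamenable. So the Rokhlin entropy is zero by Seward's theorem.
\end{proof}

To pass from equivalence relations to factors we use the theorem of Popa--Vaes \cite{PV}: if $\Gamma$ is a nonamenable discrete subgroup of a connected noncompact simple Lie group of rank one with finite center, then for every free ergodic p.m.p.\ action $\Gamma\actson(X,\mu)$, the algebra $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy. By \cite{FM}, it follows that if two such crossed products are stably isomorphic, then so are the orbit relations. In particular, they have the same exponent.

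\begin{proof}[Proof of Corollary \ref{C:tori}]
Let $\pi$ be either $\pi_n$ or the direct sum of $k$ copies of the standard representation, and let $d$ be its dimension. By the Fourier transform,
\[L(\ZZ^d\rtimes\pi(\Gamma))\cong L^\infty(\TT^d)\rtimes\pi(\Gamma),\]
where $\gamma$ acts on $\TT^d=\RR^d/\ZZ^d$ by the inverse transpose of $\pi(\gamma)$. The contragredient of $\pi$ has the same weights as $\pi$.

The action of $\pi(\Gamma)$ is essentially free, since the fixed points of a nontrivial automorphism of a torus form a proper closed subgroup. Every finite-index subgroup of $\Gamma$ is nonamenable, hence Zariski dense in $\SL_2(\RR)$, and so fixes no nonzero vector under $\pi$. Thus the nonzero orbits in $\ZZ^d$ are infinite, and the action is ergodic. The group $\pi(\Gamma)$ is isomorphic to $\Gamma$ or to its image in $\PSL_2(\ZZ)$, so the theorem of Popa--Vaes applies.

By Theorem \ref{T:main}(iv), the stable isomorphism class of the factor determines $2\delta_\Gamma/w(\pi)$. Here $0<\delta_\Gamma\le1$, as for any nonelementary Fuchsian group. The weights of $\pi_n$ are $n-1,n-3,\dots,1-n$, so $w(\pi_n)=\lfloor n^2/4\rfloor$. This is strictly increasing for $n\ge2$. For $k$ copies of the standard representation we have $w(\pi)=k$.
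\end{proof}

\begin{proof}[Proof of Corollary \ref{C:homogeneous}]
Let $H=\PSL_2(\RR)$. For $\gamma\ne e$ and $h\in\Lambda$, the set $\{y\in H:y^{-1}\gamma y=h\}$ is empty or a coset of the centralizer of $\gamma$, and so is null. Thus $\Gamma\actson H/\Lambda$ is essentially free. It is mixing by the Howe--Moore theorem \cite{HM}. The derivative of the action is the adjoint representation, which has weights $2,0,-2$. Applying Theorem \ref{T:main}(iv) to the preimage of $\Gamma$ in $\SL_2(\RR)$, we see that the exponent is $\delta_\Gamma$. The statement about crossed products follows from \cite{PV} as before.

For the last assertion, take the fundamental groups of the complete hyperbolic pairs of pants with three funnels of equal waist. These are discrete free subgroups of $H$ of rank two. Their Poincar\'e exponents vary continuously with the waist and take every value in $(0,1)$ (see \cite{McM}).
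\end{proof}

Our upper bound relies on (\ref{E:linear}), which says that an affine action is linear in suitable charts. For a general smooth action we have proved only a lower bound. For a toral automorphism $\gamma$, the limit of $\frac1m\log J(\gamma^m)$ is the Kolmogorov--Sinai entropy of $\gamma$. So $\delta_J$ may be viewed as a growth rate of the group in which entropy takes the place of length. This suggests the following question.

\begin{question}
Let a free group act essentially freely and ergodically on a closed manifold by volume-preserving $C^\infty$ diffeomorphisms. Is there a formula for the exponent of the orbit relation in terms of the Lyapunov exponents of random walks on it?
\end{question}

\appendix

\section{Free Semigroups in Fuchsian Groups}

Here we prove the lemma used in Theorem \ref{T:affine}. It is needed because a Fuchsian group may be infinitely generated or contain parabolic elements, and then the norm of a matrix does not control its word length in the way required in case (a). The argument is a version of the construction of Bishop--Jones \cite{BJ}.

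\begin{lemma}\label{L:semigroup}
Let $\Gamma$ be a nonamenable discrete subgroup of $\SL_2(\RR)$, and put $\Gamma_T=\{\gamma\in\Gamma:T/2<\|\gamma\|\le T\}$. There is a constant $C$ such that for all large $T$ there is a finite $A\subseteq\Gamma$ with the following properties: $|A|\ge|\Gamma_T|/C$, every $a\in A$ has $\|a\|\le CT$, and for every $m$ the $|A|^m$ products $a_1\cdots a_m$, with $a_i\in A$, are distinct in $\PSL_2(\RR)$.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on the real projective line $\mathbb P$, with the angle metric $d$. Write $U(\xi,r)$ for the open ball of radius $r$ about $\xi$. If $\gamma=k\,\mathrm{diag}(t,t^{-1})k'$ with $k,k'$ rotations and $t=\|\gamma\|>1$, let $\gamma^+$ and $\gamma^-$ be the lines through $ke_1$ and $(k')^{-1}e_2$. We need two direct computations. First,
\begin{equation}\label{E:contract}
\tan d(\gamma\xi,\gamma^+)=t^{-2}\cot d(\xi,\gamma^-)\quad\text{for }\xi\ne\gamma^-.
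\end{equation}
Second, suppose that $\gamma_1,\gamma_2$ have norms $t_1,t_2\in(T/2,T]$, and put $\phi=d(\gamma_1^+,\gamma_2^+)$. Up to rotations on either side, $\gamma_1^{-1}\gamma_2$ has entries of absolute values $(t_2/t_1)^{\pm1}\cos\phi$ and $(t_1t_2)^{\pm1}\sin\phi$. So for $T\ge2$,
\begin{equation}\label{E:close}
\|\gamma_1^{-1}\gamma_2\|\le2+T^2d(\gamma_1^+,\gamma_2^+).
\end{equation}

The group $\Gamma$ is nonelementary, so it contains a hyperbolic element $h$ and has no fixed point in $\mathbb P$. Let $I$ be a closed arc which contains the attracting point of $h$ in its interior and does not contain the repelling point. Applying large positive and negative powers of $h$, we see that every $\Gamma$-orbit meets both the interior and the complement of $I$. By compactness there are a finite $F\subseteq\Gamma$ and $r>0$ such that for every $\xi\in\mathbb P$ we can find $f,g\in F$ with
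\[fU(\xi,r)\subseteq I\qquad\text{and}\qquad gI\cap U(\xi,r)=\varnothing.\]

For $\gamma\in\Gamma_T$ choose such an $f$ for $\xi=\gamma^+$, and such a $g$ for $\xi=\gamma^-$. A single pair $(f,g)$ serves for a subset $B\subseteq\Gamma_T$ of size at least $|\Gamma_T|/|F|^2$. By (\ref{E:contract}) there is a constant $C_1$, depending only on $r$, such that
\[\gamma gI\subseteq U_\gamma:=U(\gamma^+,C_1T^{-2})\quad\text{for }\gamma\in B.\]
For large $T$ we have $C_1T^{-2}<r$, and so $fU_\gamma\subseteq I$.

If $U_{\gamma_1}$ meets $U_{\gamma_2}$, then $\|\gamma_1^{-1}\gamma_2\|\le2+2C_1$ by (\ref{E:close}). Since $\Gamma$ is discrete, it has only a finite number $C_2$ of elements of norm at most $2+2C_1$. So there is a subset $B'\subseteq B$, with $|B'|\ge|B|/C_2$, for which the sets $U_\gamma$ are pairwise disjoint.

Put $A=fB'g$. The bounds on the size of $A$ and on the norms of its elements hold with a constant independent of $T$. The arcs $aI$, $a\in A$, are pairwise disjoint subsets of $I$. By induction on $m$, the arcs $a_1\cdots a_mI$ are pairwise disjoint as $(a_1,\dots,a_m)$ ranges over all $m$-tuples in $A$. Hence these products are distinct in $\PSL_2(\RR)$.
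\end{proof}

\end{document}
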